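# Global Inverse Problem for Three-Dimensional Frobenius Manifolds: Singularities of the Free Energy and Monodromy Data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We continue the free energy of a three-dimensional semisimple Frobenius manifold, as a function of the flat coordinates, along arbitrary paths. Every movable singularity is a branch point with exponent $5/2$ or a collision of two or three canonical coordinates. For non-resonant $\mu$ and for $\mu=-1$ we locate the collisions in terms of the monodromy data. The singular set is countable exactly when the braid orbit of the Stokes matrix is bounded.

We apply this to the generating function of rational plane curves. Its singular points, on all sheets, form a countable set together with a Cantor set. The latter is an explicit affine image of the set of limits of slopes of exceptional bundles on $\mathbf{CP}^2$.

## 1. Introduction

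In dimension three the WDVV equations for the free energy read
$$F=\tfrac12\left[(t^1)^2t^3+t^1(t^2)^2\right]+f(t^2,t^3),\qquad f_{222}f_{233}+f_{333}=f_{223}^2. \tag{1}$$
One also requires $EF=(3+2\mu)F$ up to quadratic terms, where
$$E=t^1\partial_1+\big((1+\mu)t^2+r_2\big)\partial_2+(1+2\mu)t^3\partial_3 .$$
A solution is *semisimple* if the eigenvalues of multiplication by $E$, the canonical coordinates, are generically distinct. Dubrovin [Du] labelled such solutions by monodromy data and reduced them to a Painlevé VI equation $PVI_\mu$. The data include a Stokes matrix with entries $(x_0,x_1,x_\infty)$, defined up to the braid group.

Guzzetti [G] solved the inverse problem in parametric form, expressing $t$ and $F$ through a transcendent $y(x)$ whose critical behaviour he found for $x_i\ne\pm2$. He eliminated $x$ locally, near a regular point or near a critical point with rational exponents. He left open the inversion in the oscillatory case, and the global analytic properties of Kontsevich's function
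$$\Phi(X)=\sum_{k\ge1}\frac{N_k}{(3k-1)!}\,e^{kX}. \tag{2}$$
Here $N_k$ counts rational plane curves of degree $k$ through $3k-1$ points.

The behaviour of $y(x)$ near $x=0,1,\infty$ has since been tabulated, and its poles there have been studied [G2]. Less is known about $F(t)$. Following Di Francesco–Itzykson [DI] and Zinger [Z], Tian and Wei [TW] continued (2) slightly beyond its line of convergence $\Re X=X_0$, with branch points of exponent $5/2$ at $X_0+2\pi i\mathbf Z$. Guo, Tian and Xu [GTX] use this dominant singularity to obtain asymptotics in all genera. To our knowledge, no other singular point of (2) has been located.

### Results

Assume $\mu\ne0,-\frac12$. Take $r_2=3$ if $\mu=-1$, and $r_2=0$ otherwise. By quasi-homogeneity, a semisimple $F$ is determined by the germ
$$\Phi(X)=f\big(X,-1/(1+2\mu)\big).$$
For $QH^*(\mathbf{CP}^2)$ we have $\mu=-1$, and this germ is (2). Put
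$$c=(1+\mu)X+r_2,\qquad h=-\mu c,\qquad \ell=-\mu(\mu+1),\qquad \nu=2\mu+1 .$$
All paths lie in $\{h\ne0\}$. This excludes only $X=0$, and nothing when $\mu=-1$. A point $X_*$ is *singular* if, for some continuous path $X(t)$ with $X(1)=X_*$, the germ continues along $[0,1)$ but not to $t=1$.

**i)** We first classify the singularities.

**Theorem 1 [Section 3].** *If $\Phi$ continues along $[0,1)$, then $\Phi''$ and the canonical coordinates (at $t^1=0$) have finite limits as $t\to1$. If $\Phi$ does not continue to $t=1$, exactly one of the following holds.*

1. ***Branch point.** The three limits are distinct, and $\Phi=\Phi_1+(X-X_*)^{5/2}\Phi_2$ with $\Phi_1,\Phi_2$ holomorphic and $\Phi_2(X_*)\neq0$.*
2. ***Double collision.** Exactly two limits coincide.*
3. ***Triple collision.** All three coincide.*

**ii)** We locate the collisions using the $2\times2$ Fuchsian system of [G], normalized at infinity. Section 2 gives the precise definitions.

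An *arc* $e$ joins $\infty$ to one of the three finite poles. It determines a solution, also written $e$, and the monodromy $g_e$ around the other two poles. The traces of the $g_e$ are the numbers $2-s^2$, where $s$ runs over the Stokes entries in the braid orbit. Solutions have a *slope* $\theta$, which the monodromy at infinity shifts by a constant $\kappa$.

A *chain* is a sequence of arcs $e_n$, each a neighbour of the next, such that $\operatorname{tr}g_{e_n}\to\infty$ and $\theta(e_n)$ converges. Its *limit* is $\lim\theta(e_n)$.

Let $\psi=\Gamma'/\Gamma$, let $\gamma$ be Euler's constant, and set
$$X_\infty=6\log3+6\gamma-3=7.0549\ldots$$

| | $2\mu\notin\mathbf Z$ | $\mu=-1$ |
|---|---|---|
| $\kappa$ | $-2\mu$ | $3$ |
| $2\pi i\,Z(X)$ | $\log\dfrac{\Gamma(-\nu)\,h^{2\nu}}{\Gamma(\nu)}$ | $X-X_\infty$ |
| $2\pi i\,H(\rho)$ | $2\log\dfrac{\rho^\nu\,\Gamma(\rho-\mu)}{\Gamma(\rho+\mu+1)}$ | $6\psi(\rho)+\dfrac3\rho-6\log\rho$ |

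The sign $\equiv$ means equality modulo $\kappa\mathbf Z$, and also modulo $\mathbf Z$ when $2\mu\notin\mathbf Z$. This absorbs the choice of logarithms.

**Theorem 2 [Sections 4, 5].** *Let $2\mu\notin\mathbf Z$ or $\mu=-1$, with arbitrary monodromy data.*

*(a) At a double collision,*
$$Z(X_*)\equiv\theta(v)+H(\rho), \tag{3}$$
*where $v$ is an eigenvector of some $g_e$ with eigenvalue $e^{2\pi i\rho}$. Conversely, let $e,v,\rho$ be such data, with $\rho\notin\mathbf R$ and $\rho\notin\pm\mu+\mathbf Z$. Then some double collision satisfies (3). It is a transcendental singularity and a limit of branch points.*

*(b) At a triple collision, $Z(X_*)\equiv\theta$ for the limit $\theta$ of some chain. Conversely, for every chain there is a triple collision satisfying this relation, and it is a transcendental singularity.*

**Corollary.** *For these $\mu$, the set of singular points is countable if and only if the braid orbit of the Stokes matrix is bounded.*

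The spiral domains of [G] lead to the collisions in (a). The collisions in (b) can be reached while $x$ stays away from $0,1,\infty$.

**iii)** For an exceptional bundle $\mathcal E$ on $\mathbf{CP}^2$ of rank $r$, put
$$\theta_{\mathcal E}=\frac{c_1}{r},\qquad w_{\mathcal E}=\frac{3-\sqrt{9-4/r^2}}2,\qquad \eta_{\mathcal E}=\frac1{2\pi}\log\frac{3-w_{\mathcal E}}{w_{\mathcal E}} .$$
The intervals $(\theta_{\mathcal E}-w_{\mathcal E},\theta_{\mathcal E}+w_{\mathcal E})$ are disjoint. Their complement $\mathcal C\subset\mathbf R$ is a periodic Cantor set [Dr, CHW]. Define
$$\begin{aligned}
S_2&=\Big\{X_\infty+2\pi i(\theta_{\mathcal E}\pm w_{\mathcal E})+6\psi(\rho)+\tfrac3\rho-6\log\rho\ :\ \rho\in\mathbf Z_{\ge0}+\tfrac12\pm i\eta_{\mathcal E}\Big\},\\
S_2'&=\Big\{X_\infty+2\pi i\theta_{\mathcal E}+3\psi(\rho)+3\psi(1-\rho)-3\log\big(\rho(1-\rho)\big)\ :\ \rho\in\mathbf Z+\tfrac12+i\eta_{\mathcal E}\Big\},\\
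S_3&=X_\infty+2\pi i\,\mathcal C .
\end{aligned}$$
Here $\mathcal E$ runs over all exceptional bundles, and the two signs in $S_2$ agree.

**Theorem 3 [Section 6].** *The singular set of Kontsevich's function (2) is $S=S_1\cup S_2\cup S_3$. Here $S_1$ is the countable set of branch points, $S_2$ is the set of double collisions, and $S_3$ is the set of triple collisions. Moreover:*

1. *$S_1$ lies in a vertical strip and has no accumulation point outside $S_2\cup S_2'\cup S_3$.*
2. *$\overline{S_1}=\overline S=S\cup S_2'$. Thus $\Phi$ continues along every path avoiding a closed, totally disconnected set.*
3. *$(\Phi,\Phi',\Phi'')$ has a finite limit at every singularity. At a triple collision the limit is $\left(-\frac{189}2,-\frac{135}4,-\frac{27}2\right)$.*

In particular, the singularities of the series (2) determine the slopes of all exceptional bundles, as the midpoints of the gaps of $\mathcal C$.

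Section 2 sets up the equations, Sections 3–6 contain the proofs, and Section 7 lists what remains open.

## 2. The Linear Equation and its Monodromy Data

### 2.1 Reduction of the WDVV equations

On $t^3=-1/(1+2\mu)$ we have $E=t^1\partial_1+c\partial_2-\partial_3$. Put $C=Ef_{22}$, $B=Ef_{23}$, $A=Ef_{33}$. Multiplication by $E$ and by $\partial_2$ act on covectors by
$$U=\begin{pmatrix}t^1&c&-1\\ B&t^1+C&c\\ A&B&t^1\end{pmatrix},\qquad W=\begin{pmatrix}0&1&0\\ f_{223}&f_{222}&1\\ f_{233}&f_{223}&0\end{pmatrix}.$$
With $\hat\mu=\operatorname{diag}(\mu,0,-\mu)$, associativity and quasi-homogeneity give
$$[U,W]=0,\qquad \partial_XU=W+[\hat\mu,W]. \tag{4}$$
In components, $C_X=f_{222}$, $B_X=(1-\mu)f_{223}$ and $A_X=(1-2\mu)f_{233}$. Also, by definition,
$$f_{223}=cf_{222}-C,\qquad f_{233}=cf_{223}-B,\qquad f_{333}=cf_{233}-A .$$
Hence $\Phi''-C$ is constant, and $\Phi$ continues along a path exactly when $A,B,C$ do. Set
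$$\lambda=t^1+C+c^2,\quad D=c^3+cC-B,\quad \alpha=-2C-3c^2,\quad \beta=(C+c^2)^2+A+2cD .$$
Then
$$\det U=\Delta(\lambda):=\lambda^3+\alpha\lambda^2+\beta\lambda-D^2 .$$
The canonical coordinates are $\lambda-\lambda_i$, where $\lambda_1,\lambda_2,\lambda_3$ are the roots of $\Delta$.

Equation (1) becomes $Df_{222}=\beta-3cD$, so semisimplicity implies $D\not\equiv0$. Relations (4) are equivalent to the following system for $m=(\alpha,\beta,D)$:
$$\alpha_X=6h-\frac{2\beta}D,\qquad \beta_X=3D+4h\alpha-\frac{\alpha\beta}D,\qquad D_X=-\alpha-\frac{h\beta}D,\qquad h_X=\ell . \tag{5}$$

A dot denotes $D\,d/dX$. This change of time, used in [TW] for (2), makes the system polynomial. From (5),
$$\partial_X\Delta=\Big(2h-\frac\beta D+\frac D\lambda\Big)\partial_\lambda\Delta+\frac{\beta}{D\lambda}\Delta .$$
Since $\lambda_1\lambda_2\lambda_3=D^2$, it follows that, for $\{i,j,k\}=\{1,2,3\}$,
$$\dot\lambda_i=\beta-2hD-\lambda_j\lambda_k,\qquad (\operatorname{disc}\Delta)^{\displaystyle\cdot}=-2\alpha\operatorname{disc}\Delta . \tag{6}$$

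### 2.2 The linear equation

From now on a prime on a function of $\lambda$ means $\partial_\lambda=\partial_{t^1}$. Consider Dubrovin's system
$$U\xi'=\hat\mu\xi,\qquad \partial_X\xi|_{t^1}=W\xi' .$$
It is compatible: by (4), if $\xi$ satisfies the second equation, so does $U\xi'-\hat\mu\xi$.

Write $\xi=(p,\xi_2,\xi_3)$. Adding $c$ times, respectively $t^1$ times, the first row to the second and third rows gives
$$\lambda\xi_2'=(D-c\lambda)p'-hp,\qquad \Delta p'/\lambda+h(D/\lambda-c)p=\mu(t^1p-\xi_3).$$
Differentiating the last identity and using the first row, we obtain
$$\Big(\frac{\Delta p'}\lambda\Big)'+\Big(\ell+\frac{h^2}\lambda-\frac{hD}{\lambda^2}\Big)p=0. \tag{7}$$
The equation in $X$ becomes
$$\partial_Xp|_\lambda=\Big(2h-\frac\beta D+\frac D\lambda\Big)p'-\frac h\lambda p . \tag{8}$$

The map $\xi\mapsto p$ has kernel spanned by $(0,1,0)$, and the quotient is the $2\times2$ system of [G, Ch. 1]. With $\tilde p=(\Delta p'+hDp)/\lambda$, equation (7) reads
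$$\Delta p'=-hDp+\lambda\tilde p,\qquad \Delta\tilde p'=-\big(\ell\Delta+h^2(\lambda^2+\alpha\lambda+\beta)\big)p+hD\tilde p . \tag{9}$$
So the finite singularities are the roots of $\Delta$. The monodromy has determinant one, and at a simple root it is a nontrivial transvection.

For $2\mu\notin\mathbf Z$, normalize two solutions by
$$p^+=(-\lambda)^\mu\big(1+O(\lambda^{-1})\big),\qquad p^-=(-\lambda)^{-\mu-1}\big(1+O(\lambda^{-1})\big),$$
the brackets being power series in $1/\lambda$. For $\mu=-1$, take
$$p^+=1+\frac{9\log(-\lambda)-3X}\lambda+O(\lambda^{-2}\log\lambda),\qquad p^-=\frac1\lambda+O(\lambda^{-2}).$$
These solutions satisfy (8). Indeed, the difference of its two sides solves (7) and has both leading coefficients zero. Therefore monodromy matrices in the basis $p^\pm$ are local first integrals of (5).

The *slope* of $c_+p^++c_-p^-$ is
$$\theta=\frac1{2\pi i}\log\frac{c_-}{c_+}\in\mathbf C/\mathbf Z\quad(2\mu\notin\mathbf Z),\qquad\quad \theta=\frac{c_-}{6\pi i\,c_+}\in\mathbf C\quad(\mu=-1).$$
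Let $M$ be the monodromy along a large positive circle. It adds $\kappa$ to slopes, and only its eigenvectors have no finite slope.

### 2.3 Arcs

An *arc* is an isotopy class of simple paths from $\infty$ to a root, avoiding the other roots, together with a determination of $\log(-\lambda)$ at $\infty$. Arcs are transported with the roots.

Fix a nonzero constant skew form $\langle\,,\rangle$ in the basis $p^\pm$. The monodromy at the end of an arc is $T_e=1+\langle\,\cdot\,,e\rangle e$, which defines the solution $e$ up to sign. Put
$$g_e=MT_e^{-1},\qquad a_e=\langle Me,e\rangle=\operatorname{tr}M-\operatorname{tr}g_e .$$

A *distinguished system* $(e,f,f')$ consists of disjoint arcs to the three roots, whose arguments at $\infty$ decrease and differ by less than $2\pi$. Its members are called *neighbours*. We have $M=T_{f'}T_fT_e$, hence $\operatorname{tr}g_e=2-\langle f,f'\rangle^2$. The pairings are the Stokes entries, up to sign [DM, G].

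Every arc is the first member of a distinguished system, and the braid group acts transitively on these systems. In particular, $(f,f',Me)$ and $(e,g_ef,g_ef')$ are again distinguished.

The next computation is of the kind used in Bowditch's treatment of McShane's identity [B]. Write $[\delta]=\sin\pi\delta$ if $2\mu\notin\mathbf Z$, and $[\delta]=\delta$ if $\mu=-1$.

**Lemma 1.** *Let $a_e\ne0$. Then $e$ and every eigenvector $v$ of $g_e$ have finite slopes. With $\delta=\theta(v)-\theta(e)$, the eigenvalue of $v$ is $[\delta]/[\delta-\kappa]$, and*
$$[\delta][\kappa-\delta]=[\kappa]^2/a_e . \tag{10}$$
*If $e,f$ are neighbours and $a_e,a_f\to\infty$, then $\theta(f)-\theta(e)\in\{0,\pm\kappa\}+o(1)$.*

*Proof.* For vectors with finite slopes and $\delta=\theta(v)-\theta(e)$, direct substitution gives
$$\frac{\langle v,e\rangle\langle Me,v\rangle}{\langle Me,e\rangle\langle Mv,v\rangle}=\frac{[\delta][\kappa-\delta]}{[\kappa]^2}. \tag{11}$$
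Let $Mv-\langle v,e\rangle Me=\chi v$. Pairing with $v$ and with $Me$ gives
$$\langle Mv,v\rangle=\langle v,e\rangle\langle Me,v\rangle,\qquad \langle v,e\rangle=\chi\langle v,Me\rangle .$$
If $v$ were an eigenvector of $M$, the first relation would force $e\parallel v$, hence $a_e=0$. The first assertions follow.

If $e$ precedes $f$, then $MT_e^{-1}T_f^{-1}$ is a transvection. Its trace gives
$$\langle f,e\rangle\langle Me,f\rangle=a_e+a_f+2-\operatorname{tr}M .$$
So (11) with $v=f$ tends to zero. $\square$

### 2.4 The Painlevé equation

Put $L=\lambda_2-\lambda_1$, $x=(\lambda_3-\lambda_1)/L$ and $y=-\lambda_1/L$. By (6), $\dot x=x(1-x)L$ and
$$\Pi:=y(y-1)(y-x)=-\frac{D^2}{L^3},\qquad \mathcal A:=\tfrac12\big[x(x-1)y_x-y(y-1)\big]=-\frac{hD}{L^2}.$$
One more differentiation gives
$$x(x-1)\mathcal A_x=\mathcal A^2\,\Pi_y/\Pi+(x+y-1)\mathcal A-\ell\,\Pi ,$$
which is $PVI_{-\mu}$. This transcendent belongs to the system of [G] with its two components exchanged, so it has the same triple. Conversely,
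$$\frac{dX}h=\frac{\Pi\,dx}{\mathcal A\,x(1-x)},\quad L=-\frac{h^2\Pi}{\mathcal A^2},\quad \alpha=L(3y-1-x),\quad \beta=L^2\Pi_y,\quad D=\frac{hL\Pi}{\mathcal A}. \tag{12}$$
The function $y$ is meromorphic on the universal covering $\mathbf H$ of $\mathbf C\setminus\{0,1\}$. Hence every path in $\mathbf H$ that avoids the discrete set of zeros and poles of $\Pi$ and $\mathcal A$ gives an analytic continuation of $\Phi$.

## 3. Proof of Theorem 1

To treat large $m$, replace $(\alpha,\beta,D,\lambda)$ by $(\epsilon\alpha,\epsilon^2\beta,\epsilon D,\epsilon\lambda)$. Then (5) gives the vector field
$$\dot\epsilon=0,\quad \dot X=D,\quad \dot\alpha=6\epsilon hD-2\beta,\quad \dot\beta=\epsilon D(3D+4h\alpha)-\alpha\beta,\quad \dot D=-\alpha D-h\beta ,$$
and (7) becomes
$$\Big(\frac{\lambda^3+\alpha\lambda^2+\beta\lambda-\epsilon D^2}{\lambda}\,p'\Big)'+\Big(\ell+\frac{\epsilon h^2}\lambda-\frac{\epsilon hD}{\lambda^2}\Big)p=0 . \tag{13}$$
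An *integral path* is a path in $(\epsilon,X,m)$-space obtained by continuing a solution of (5) and rescaling it. Local first integrals are constant on integral paths.

**Lemma 2.** *Let $P=(\epsilon,X,m)$ with $h\ne0$ and $m\neq0$, and let $N$ be a neighbourhood of $P$. An integral path stays in $N$ if it starts close enough to $P$ and its $X$-projection has small enough diameter.*

*Proof.* Suppose first that $(\beta,D)\ne(0,0)$. Then $\dot X\ne0$ or $\ddot X=-h\beta\neq0$, so $X$ is not constant on the trajectory through $P$. In a flow box, choose a small circle in the time variable on which $X\ne X(P)$. On nearby trajectories, $|X-X(P)|$ is bounded below on this circle. The path therefore cannot cross it.

Now let $\beta=D=0$ and $\alpha\ne0$. Let $\mathcal T$ be the trace of the monodromy of (13) along $|\lambda|=|\alpha(P)|/2$. When $\epsilon=0$, this circle encloses one singular point, with exponents $0,0$, so $\mathcal T=2$. Thus $I=(2-\mathcal T)/\epsilon$ is a holomorphic first integral near $P$. On $\beta=D=0$,
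$$I=\frac{2-2\cos\big(2\pi h\sqrt{-\epsilon/\alpha}\big)}\epsilon ,$$
with value $-4\pi^2h^2/\alpha$ at $\epsilon=0$. This is never constant in $\alpha$.

Shrink $N$ to a closed ball in which $P$ is the only point having $\beta=D=0$ and the given values of $\epsilon,X,I$. If the lemma fails, there are integral paths from points tending to $P$ to first exit points tending to some $P'\in\partial N$, with $X$-diameters tending to zero. Then $P'$ has the same $\epsilon,X,I$ as $P$, so the first case applies at $P'$. The reversed paths contradict it. $\square$

*Proof of Theorem 1.* Put $\|m\|=|\alpha|+|\beta|^{1/2}+|D|$. Suppose $\|m(t_n)\|\to\infty$, and rescale the tail $t\ge t_n$ by $\epsilon_n=1/\|m(t_n)\|$. Along a subsequence, the initial points converge to a point with $\epsilon=0$, $X=X_*$ and $\|m\|=1$. By Lemma 2 one of these tails is bounded, a contradiction.

So $m(t)$ is bounded. It either tends to $0$ or has a nonzero cluster point, to which it converges by Lemma 2. Thus $m$ has a limit $(\alpha,\beta,D)$, and so do $\Phi''$ and the canonical coordinates.

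If $D\neq0$, Cauchy's theorem for (5) continues the solution to $t=1$.

If $D=0\neq\beta$, the tail lies on the trajectory through the limit. In the time $\tau$ of this trajectory,
$$X-X_*=-\tfrac12h\beta\tau^2+\dots,\qquad \alpha(\tau)-\alpha=-2\beta\tau+\dots$$
So $\Phi''$ has a square-root branch point with nonzero leading coefficient.

In both cases the limit roots are distinct, by (6). There remain $\beta=D=0\neq\alpha$, a double collision, and $m=0$, a triple collision. $\square$

## 4. Proof of Theorem 2: Double Collisions

### 4.1 Position

We use Jimbo's reduction to the hypergeometric equation [J]. Let $m\to(\alpha,0,0)$ with $\alpha\ne0$. Join the circle $|\lambda|=|\alpha|/2$ to $\infty$ along the ray $\lambda/\alpha>0$. Its monodromy is some $g_e$. Being a first integral, $g_e$ equals the monodromy of the limit equation
$$\big(\lambda(\lambda+\alpha)p'\big)'+(\ell+h^2/\lambda)p=0 .$$
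Let $\rho^2=-h^2/\alpha$. For at least one sign of $\rho$, none of $\rho-\mu$, $\rho+\mu+1$, $2\rho+1$ is a non-positive integer. For any such sign,
$$v=(\lambda/\alpha)^\rho\,{}_2F_1(\rho-\mu,\rho+\mu+1;2\rho+1;-\lambda/\alpha)$$
is an eigenvector of $g_e$ with eigenvalue $e^{2\pi i\rho}$.

Substitute $\lambda/\alpha=-\lambda\rho^2/h^2$ into the expansions at infinity [DLMF, §15.8]. For $2\mu\notin\mathbf Z$ we get
$$\frac{c_-}{c_+}=\frac{\Gamma(-\nu)}{\Gamma(\nu)}\,\frac{\Gamma(\rho+\mu+1)^2}{\Gamma(\rho-\mu)^2}\Big(\frac{h^2}{\rho^2}\Big)^{\nu}.$$
For $\mu=-1$, the solution $v$ is proportional to
$$1+\frac9\lambda\Big(\log(-\lambda)+\log\frac{\rho^2}9+1-2\gamma-2\psi(\rho)-\frac1\rho\Big)+O(\lambda^{-2}\log\lambda).$$
Both formulae give (3).

### 4.2 Existence

We use the following part of [G, Ch. 5, Theorems 1 and 2], published in [G1].

> Let a triple have no entry $\pm2$. Let $2-x_0^2=2\cos2\pi\rho$, with $\rho\notin\mathbf R$ and $\rho\notin\pm\mu+\mathbf Z$. Then $y=ax^{1-2\rho}(1+o(1))$, with $a\ne0$, as $x\to0$ in the region $|x|^{2/3}\le|x^{2\rho}|\le|x|^{1/3}$ of the universal covering.

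Given $e,v,\rho$ as in the converse statement, complete $e$ to a distinguished system $(e,f,f')$. The eigenvalues of $g_e$ have different moduli. None of $e,f,f'$ is an eigenvector, because $a_e\ne0$ and $\langle f,f'\rangle\neq0$. So for large $k$ the system $(e,g_e^kf,g_e^kf')$ has no pairing $\pm2$. Number the roots and choose the branch of $y$ so that this system gives the triple, with $x_0=\pm\langle f,f'\rangle$.

Follow the spiral $|x^{2\rho}|=|x|^{1/2}$. Cauchy's estimate in $\log x$ gives $xy_x\sim(1-2\rho)y$. Hence $\mathcal A\sim\rho y$ and $\Pi\sim-y^2$. By (12), $dX/h\sim-y\,dx/(\rho x)$, which is integrable along the spiral. Thus $X\to X_*$ with $h\ne0$, and $m\to(-h^2/\rho^2,0,0)$. By §4.1, this collision satisfies (3).

### 4.3 Nature of the singularity

Let $P$ be the limit point. Near $P$, the zeros of the vector field form the surface $\beta=D=0$. The transverse eigenvalues at $P$ are
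$$q_\pm=-\alpha(1\pm2\rho),$$
and their ratio is not real.

After multiplying the field by a constant, its real flow converges exponentially to this surface. The limit map is a holomorphic submersion and a first integral. Our path lies in its fibre over $P$. By Poincaré's linearization theorem, this fibre has coordinates in which $\dot z_\pm=q_\pm z_\pm$.

The discriminant vanishes identically on both axes, by (6), since $-2\alpha$ is not an integer multiple of $q_\pm$. Our trajectory is therefore
$$z_\pm=b_\pm e^{q_\pm\tau},\qquad b_+b_-\ne0 . \tag{14}$$
It accumulates at every point of both axes. The axes are the only invariant analytic curves through $P$, so $\Phi$ is neither holomorphic nor algebraic at $X_*$.

Since $h\neq0$, we have $D=d_+z_++d_-z_-+O(|z|^2)$ with $d_+d_-\ne0$. Along (14), the linear part vanishes on an arithmetic progression of times. In one direction of this progression $z\to0$ exponentially. By Rouché's theorem, $D$ vanishes near all sufficiently remote terms. At these zeros $\beta\ne0$, since the field does not vanish. They are branch points tending to $X_*$. $\square$

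## 5. Proof of Theorem 2: Triple Collisions

### 5.1 The Bessel limit

Define $z$ by $dz=h\,d\lambda/\sqrt{-\Delta}$, with $z=0$ at $\lambda=\infty$. Then $\lambda=-4h^2\wp(z)-\alpha/3$ for a lattice $\Lambda$.

A primitive period $\omega$, with a choice of $\arg\omega$, defines an arc $e(\omega)$. It is the image of $[0,\omega/2]$, with $\log(-\lambda)=2\log h-2\log(z/2)+o(1)$ at $\infty$. In this standard description of arcs on the four-punctured sphere, every arc occurs. Two arcs are neighbours exactly when their periods form a basis and their arguments differ by less than $\pi$. Changing the argument by $\pi$ applies $M^{\pm1}$.

Call $\omega$ *good* if $|\arg\omega|\le\pi/3$ and $\omega$ belongs to a reduced basis, that is, a pair of shortest independent periods. Good periods exist, because the lines spanned by a reduced basis meet at an angle of at least $\pi/3$. Two different good periods give neighbours.

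**Lemma 3.** *If $(\alpha/h^2,\beta/h^4,D/h^3)\to0$ through points with distinct roots, and $\omega$ is good, then*
$$\operatorname{tr}g_{e(\omega)}\to\infty,\qquad \theta(e(\omega))-Z(X)\to0 .$$

*Proof.* Rescale $\lambda$ by $h^2$, so that $h=1$ in (7). The equation becomes
$$p_{zz}+\Big(\frac{\lambda_{zz}}{\lambda_z}-\frac{\lambda_z}\lambda\Big)p_z=\Big(1+\ell\lambda-\frac D\lambda\Big)p . \tag{15}$$
The invariants of $\wp$ tend to zero. So the shortest period tends to infinity, and $\lambda\to-4/z^2$ locally uniformly for $z\ne0$.

*Choice of a line.* Put $u=\omega/|\omega|$. Consider the open strip to the left of $\mathbf R\omega$, bounded by the next parallel line through half-periods. Its width tends to infinity. In this strip $\lambda$ is injective modulo $\omega$ and omits the roots and $\infty$. Its zeros there lie on at most one line parallel to $\omega$.

Fix a large $d$. For $R=d$ or $R=3d$, every disc of radius $d$ centred on the line $z=(iR+s)u$, $s\in\mathbf R$, lies in the strip and contains no zero of $\lambda$. Koebe's quarter theorem gives, on this line,
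$$|\lambda_z|\le\tfrac4d|\lambda-b|,\qquad b\in\{0,\lambda_1,\lambda_2,\lambda_3\}.$$
Recall that $\lambda_z^2=-\prod(\lambda-\lambda_i)$. It follows that the coefficient of $p_z$ in (15) is at most $10/d$ in modulus, that $|\lambda-\lambda_i|\le16/d^2$, and that $|\lambda|\le16/d^2+o(1)$. From $|D|^2\le\prod(|\lambda|+|\lambda-\lambda_i|)$ we also get
$$\Big|\frac D\lambda\Big|^2\le|\lambda|+\sum_i|\lambda-\lambda_i|+\sum_i\frac{|\lambda_z|^2}{|\lambda||\lambda-\lambda_i|}+\frac{|\lambda_z|^2}{|\lambda|^2}=O(d^{-2})+o(1).$$

*A decaying solution.* Put $P_\pm=p_z\pm p$. For a suitable fixed $d$ we eventually have, on the line,
$$\big|\partial_zP_\pm\mp P_\pm\big|\le\tfrac1{20}\big(|P_+|+|P_-|\big).$$
Since $\Re u\ge\frac12$, the cone $|P_+|\le|P_-|$ is invariant for decreasing $s$. Inside the cone, $\partial_s\log|P_-|\le-\frac14$.

The coefficients of (15) have period $\omega$. The backward period map sends the projectivized cone, a closed disc, into itself, so it has a fixed point. This gives a solution $v$ which lies in the cone for all $s$, is bounded by $e^{-s/4}|P_-(0)|$ for $s\geq0$, and satisfies
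$$v(z+\omega)=\chi\,v(z),\qquad |\chi|\le e^{-|\omega|/4}\to0 .$$

*Its monodromy.* Let $e=e(\omega)$. For $z\in(0,\omega/2)$, continuation through the strip gives
$$(M^{-1}v)(z)=v(-z),\qquad (T_e^{-1}v)(z)=v(\omega-z).$$
Hence $g_ev=\chi v$. So $\operatorname{tr}g_e\to\infty$, and $\theta(v)-\theta(e)\to0$ by the eigenvalue formula in Lemma 1.

*Its slope.* Normalize $P_-=1$ at $s=0$, and take any subsequence on which $R$, $u$ and the initial values converge. The limit of $v$ is a nonzero decaying solution of
$$p_{zz}-p_z/z=(1-4\ell/z^2)\,p .$$
As $1-4\ell=\nu^2$, it is a multiple of $zK_\nu(z)$. The solutions $p^\pm$ depend continuously on $m$, so it remains to expand this function.

Restore $h$, so that $(z/2)^2=-h^2/\lambda$. For $2\mu\notin\mathbf Z$, the expansion of $K_\nu$ at $0$ gives $c_-/c_+=\Gamma(-\nu)h^{2\nu}/\Gamma(\nu)$. For $\mu=-1$,
$$zK_1(z)=1+\frac{9\log(-\lambda)-3X_\infty}\lambda+\dots$$
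In both cases the slope is $Z(X)$. $\square$

### 5.2 From a collision to a chain

Let $m(t)\to0$. Perturb the path to avoid the isolated zeros of the discriminant, and continue $\log h$ along it.

For each arc, the times at which it is good form a closed set. These sets form a locally finite cover of $[0,1)$. Each is bounded away from $1$, by Lemma 3. So there is a sequence of distinct arcs in which consecutive terms are simultaneously good, at times tending to $1$. By Lemma 3 it is a chain with limit $Z(X_*)$.

### 5.3 From a chain to a collision

**Lemma 4.** *Let $\mathcal K\subset\mathbf C\setminus\{0,1\}$ be compact and let $\delta>0$ be small. There is $K$ such that no solution of $PVI_{-\mu}$ has $|y|\ge K$ on a connected set joining a point of $\mathcal K$ to the circle of radius $\delta$ about it.*

*Proof.* We use the elliptic form [M] of the equation:
$$u_{\tau\tau}=k\,\wp'(u;\tau),\qquad y=\frac{\wp(u)-e_1}{e_2-e_1},\qquad k=-\frac{\nu^2}{8\pi^2}\ne0 .$$
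Where $y$ is large, take $u$ near $0$. Then $v=u^2$ is holomorphic, and for $|v|\le v_0$,
$$vv_{\tau\tau}-\tfrac12v_\tau^2=-4k+v^2G(v,\tau)$$
with $G$ holomorphic. Differentiating gives $|v_{\tau\tau\tau}|\le \mathrm{const}\cdot(|v|+|v_\tau|)$.

If the lemma fails, there are solutions $v_n$ tending to zero on connected sets of fixed size, which start at points $\tau_n$ of a compact set. Fix a small $\epsilon_0$. Let $\epsilon_n\le\epsilon_0$ be maximal subject to
$$\epsilon_n|v_n'(\tau_n)|+\epsilon_n^2|v_n''(\tau_n)|\le v_0/4 .$$
By Gronwall's inequality, the functions $v_n(\tau_n+\epsilon_ns)$ are bounded by $v_0$ for $|s|<1$. A subsequence converges to some $V$.

The limit is not constant: either $|V'(0)|+|V''(0)|=v_0/4$, or $V'(0)^2=8k\epsilon_0^2$. But $V$ vanishes somewhere on every circle $|s|=r<1$, a contradiction. $\square$

Let $(e_n)$ be a chain with limit $\theta$, and let $\omega_n$ be the period of $e_n$.

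*Choice of a path.* The points of $\mathbf H$ at which two independent periods have minimal length form the tree dual to the Farey tessellation. This tree projects into a compact subset of $\mathbf C\setminus\{0,1\}$. The part of it on which $\omega_n$ is shortest is a line. Consecutive lines share an edge, because $\omega_n,\omega_{n+1}$ form a basis. Take a path that runs along these lines in succession.

By Lemma 4, for large $K$ the components of $\{|y|\ge K\}$ meeting the tree are uniformly small. Choose $K$ to be a regular value, and go around these components along their outer boundaries. Then move the path slightly off the zeros of $\Pi$ and $\mathcal A$.

On the new path $y$ is bounded. On its $n$-th part, $\omega_n$ is nearly shortest, and every good period equals $\pm\omega_n$ or forms a basis with it. By §2.4, $\Phi$ continues along the corresponding path in $X$.

*The roots merge.* We claim that $L/h^2\to0$. Otherwise, rescale $\lambda$ by $L$ along a sequence on which $h^2/L$ is bounded. System (9) then has bounded coefficients and separated poles. Its traces for nearly shortest periods are bounded, which contradicts $\operatorname{tr}g_{e_n}\to\infty$. Since $x$ and $y$ are bounded, all $\lambda_i/h^2\to0$, and Lemma 3 applies.

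*Convergence of $X$.* Up to a power of $M$, a good arc on the $n$-th part is $e_n$ or a neighbour of it. Lemmas 1 and 3 give
$$Z(X(t))=\theta+j(t)\kappa+o(1),$$
where the integer $j(t)$ is at bounded distance from $\arg\omega_n(t)/\pi$. This argument is continuous on each part and jumps by less than $\pi$ between parts.

So locally in $t$, the integer $j$ lies in a window of fixed length. Within such a window, distinct values of $j\kappa$ (taken modulo $1$ if $2\mu\notin\mathbf Z$) are a fixed distance apart. Since $Z(X(t))$ is continuous, $j\kappa$ is eventually constant. Therefore $X(t)\to X_*$ with $Z(X_*)\equiv\theta$, and $m\to0$.

If $\Phi$ were holomorphic or algebraic at $X_*$, then $x$ would converge in $\mathbf C\setminus\{0,1\}$. The path would converge in $\mathbf H$, and only finitely many periods $\omega_n$ could occur. This is impossible, because the traces diverge. Theorem 2 is proved. $\square$

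### 5.4 Proof of the Corollary

Branch points are countable, being isolated points of a connected Riemann surface. Double collisions are countable by (3). If the orbit is bounded, there are no chains, so the singular set is countable.

Suppose the orbit is unbounded, and take a distinguished system $(e,f,f')$ with $|a_e|$ large. By (10), the eigenvectors of $g_e$ have slopes $\theta(e)+\delta_e$ and $\theta(e)+\kappa-\delta_e$, where $0\neq\delta_e=O(1/a_e)$.

The arcs $g_e^kf$ and $M^{-1}g_e^kf$ are neighbours of $e$. As $k\to\pm\infty$, the vector $g_e^kf$ grows and its direction tends to one or the other eigenline of $g_e$. These are not eigenlines of $M$. So $e$ has two neighbours with arbitrarily large traces, whose slopes are arbitrarily close to the distinct numbers $\theta(e)\pm\delta_e$.

Iterating with rapidly increasing traces gives a binary tree of chains with pairwise distinct limits. Each singular point accounts for only countably many limits. By Theorem 2(b), the singular set is uncountable. $\square$

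## 6. Kontsevich's Solution: Proof of Theorem 3

Now $\mu=-1$, $c=h=3$, $\ell=0$, and
$$C=\Phi'',\qquad B=6\Phi''-2\Phi',\qquad A=27\Phi''-27\Phi'+6\Phi .$$
Assertion 3 follows from the convergence of $m$, the stated values corresponding to $m=0$. Since (2) is $2\pi i$-periodic, so is the set of singular points of each type.

### 6.1 Monodromy data

The Stokes matrix is known [Du], but we need the monodromy in the basis $p^\pm$.

Put $\epsilon=e^{X/3}$ and $t^1=-\epsilon\zeta$, and let $X\to-\infty$. Then $A=3\epsilon^3+O(\epsilon^6)$ and $B,C=O(\epsilon^3)$. Equation (7) tends to
$$\big((\zeta^3-27)p_\zeta\big)_\zeta+\zeta p=0 . \tag{16}$$

For $|\zeta|>4$ and small $\epsilon$, each solution is $u+v\log\zeta$, with $u,v$ holomorphic including at $\infty$. Let $u_1,v_1$ be their coefficients of $1/\zeta$, and put $(r,d)=(2\pi iv_1,3u_1)$. The expansions of $p^\pm$ show that $(r,d)$ is a multiple of $(6\pi ic_+,c_-)$, by a factor depending only on $\epsilon$. In particular $\theta=d/r$.

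The coordinates $(r,d)$ are contour integrals over $|\zeta|=5$, so they pass to the limit. The monodromy can therefore be computed from (16).

Let $\mathcal F={}_2F_1(\frac13,\frac23;1;\cdot)$. Equation (16) has the solutions $\zeta^{-1}\mathcal F(27\zeta^{-3})$ and $\zeta^{-1}\mathcal F(1-27\zeta^{-3})$. Moreover,
$$\mathcal F(1-z)=-\tfrac{\sqrt3}{2\pi}\,\mathcal F(z)\log(z/27)+z\cdot(\text{holomorphic}).$$
So these solutions have $(u_1,v_1)=(1,0)$ and $(0,3\sqrt3/2\pi)$, and the monodromy at $\zeta=3$ is $(r,d)\mapsto(r+3d,d)$. The rotation of $\zeta$ by $2\pi/3$ acts, up to a scalar, by $(r,d)\mapsto(r,d+r)$.

It follows that the three radial arcs form a distinguished system with vectors
$$(1,0),\ (1,1),\ (1,2),\qquad\text{for the form}\quad\langle(r,d),(r',d')\rangle=3(dr'-rd').$$
These are the pairs $(\text{rank},c_1)$ of $\mathcal O,\mathcal O(1),\mathcal O(2)$. Up to sign, the braid move $(e,f)\mapsto(f-\langle f,e\rangle e,\,e)$ is the mutation of exceptional pairs.

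We use two known facts [DLP, GR; CHW, §§2, 4].

- The exceptional bundles are exactly the members of the collections obtained from this one by mutations.
- Their slopes are parametrized increasingly by the dyadic rationals. The bundles attached to $\frac p{2^q},\frac{2p+1}{2^{q+1}},\frac{p+1}{2^q}$ form such a collection. Each point of $\mathcal C$ is the limit of the slopes produced by repeated bisection.

Thus the slopes of arcs are the numbers $\theta_{\mathcal E}$, with
$$a_e=9r^2,\qquad \operatorname{tr}g_e=2-9r^2 .$$
Bisection shows that every point of $\mathcal C$ is the limit of a chain. Conversely, every limit of slopes of growing rank lies in $\mathcal C$, since each gap contains only one exceptional slope.

### 6.2 The collisions

By Theorem 2(b) and periodicity, the triple collisions form $S_3$.

Equation (10) reads $\delta(3-\delta)=1/r^2$, so $\delta=w_{\mathcal E}$ or $\delta=3-w_{\mathcal E}$. The corresponding eigenvalues are $-e^{-2\pi\eta_{\mathcal E}}$ and $-e^{2\pi\eta_{\mathcal E}}$. Hence $\rho$ is never real, and in §4.1 we may take $\Re\rho>0$. By Theorem 2(a) and periodicity, the double collisions form $S_2$, and $S_2\subset\overline{S_1}$.

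We have $H(\rho)\to0$ as $\Re\rho\to+\infty$, and the endpoints of the gaps are dense in $\mathcal C$. Therefore $S_3\subset\overline{S_1}$.

### 6.3 Accumulation of the branch points

Let $X_n\in S_1$, with corresponding points $m_n=(\alpha_n,\beta_n,0)$. We show that, modulo $2\pi i$, some subsequence of $X_n$ is constant or converges to a point of $S_2\cup S_2'\cup S_3$. This proves assertion 1.

*The $m_n$ are bounded.* Otherwise, rescale as in Section 3. Along a subsequence, (13) tends to $((\lambda^2+\alpha\lambda+\beta)p')'=0$ with $(\alpha,\beta)\ne0$. The limit cubic has a simple root, so a fixed loop encloses the other two. Since $p=1$ solves the limit equation, the trace along this loop tends to $2$. This contradicts $2-9r^2\le-7$.

So we may assume $m_n\to m_*$. If $m_*=0$, Lemma 3 gives a subsequence converging modulo $2\pi i$ to a point of $S_3$.

If $m_*\ne0$, fix an arc to a simple root of the limit cubic. The traces $2-9r_n^2$ converge, so the rank is eventually constant. After passing to a subsequence and shifting $X_n$ by periods, this arc has a fixed slope $\theta_{\mathcal E}$. Its limit solution has finite slope, since $a_e=9r^2\ne0$. Hence $X_n$ converges to some $X_*$. There are three cases.

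*Case $\beta_*=0$.* The computation of §4.1 gives $X_*\in S_2$.

*Case $\Delta=\lambda(\lambda-b)^2$.* The limit equation is $((\lambda-b)^2p')'+9p/\lambda=0$. Its exponents at $b$ are $-\rho$ and $\rho-1$, where $\rho(1-\rho)=9/b$. By the value of the trace, we may take $\rho\in\mathbf Z+\frac12+i\eta_{\mathcal E}$.

With $z=b/(b-\lambda)$, the solution holomorphic at $\lambda=0$ is $(1-z)\,{}_2F_1(\rho,1-\rho;2;1-z)$. By [DLMF, §15.8], it is proportional to
$$1+\rho(1-\rho)\,z\big(\log z+2\gamma-1+\psi(\rho)+\psi(1-\rho)\big)+O(z^2\log z).$$
Equating its slope to $\theta_{\mathcal E}$ gives $X_*\in S_2'$.

*Case of distinct roots.* The triples at $m_n$ are integral, so they eventually equal the triple at $m_*$, up to two signs. Their entries are nonzero multiples of $3$. Such a triple determines the branch $y(x)$ [G, Ch. 5], and hence $m(x)$ by (12). Here $x$ is a local parameter on the trajectories, and the zeros of $D(x)$ are isolated. So eventually $m_n=m_*$, and $X_n$ is constant.

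### 6.4 The closure

It remains to prove $S_2'\subset\overline{S_1}$. Fix $\mathcal E$ and $\rho\in\mathbf Z+\frac12+i\eta_{\mathcal E}$, and let $P$ be the double collision constructed in §4.2.

Consider the curve with parameter $k$ given by
$$\Delta=(\lambda-b)^2(\lambda-k^2),\quad D=bk,\quad b=k^2-\frac{3(k-3)}{\rho(1-\rho)},\quad X=k+3\log(k-3)+\mathrm{const}.$$
Substitution in (5) shows that it is invariant, with $\dot k=b(k-3)$. For a suitable constant it passes through $P$ at $k=3/\rho$. So it is one of the axes of §4.3.

Our trajectory accumulates on this axis, hence along the whole orbit, and in particular at $k=0$. There the orbit crosses $D=0$ transversally. So branch points converge to this crossing, where $b=9/(\rho(1-\rho))$.

Along the orbit $b\ne k^2$, so the arc to the simple root is preserved. The second case of §6.3 identifies the crossing, modulo $2\pi i$, with the point of $S_2'$ attached to $(\mathcal E,\rho)$.

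Thus $\overline{S_1}=S\cup S_2'$. The real parts of the points of this set form a countable set, and the imaginary parts form a meagre set. It is therefore totally disconnected. $\square$

## 7. Conclusion

For $QH^*(\mathbf{CP}^2)$, all transcendental singularities of the free energy are now explicit. The individual branch points are not given in closed form, and we have not decided which singularities lie on the principal sheet.

For general data, the converse in Theorem 2(a) is proved only under the stated conditions on $\rho$. A collision with real $\rho$ can be a regular point, as the polynomial solutions show. Resonant values of $\mu$ other than $0,-\frac12,-1$ are covered only by Theorem 1.

## References

[B] B. H. Bowditch, Markoff triples and quasifuchsian groups, *Proc. London Math. Soc.* 77 (1998).

[CHW] I. Coskun, J. Huizenga, M. Woolf, The effective cone of the moduli space of sheaves on the plane, arXiv:1401.1613.

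[DI] P. Di Francesco, C. Itzykson, Quantum intersection rings, arXiv:hep-th/9412175.

[DLMF] *NIST Digital Library of Mathematical Functions*.

[DLP] J.-M. Drézet, J. Le Potier, Fibrés stables et fibrés exceptionnels sur $\mathbf P_2$, *Ann. Sci. ENS* 18 (1985).

[DM] B. Dubrovin, M. Mazzocco, Monodromy of certain Painlevé-VI transcendents and reflection groups, *Invent. Math.* 141 (2000).

[Dr] J.-M. Drézet, Fibrés exceptionnels et variétés de modules de faisceaux semi-stables sur $\mathbf P_2(\mathbf C)$, *J. reine angew. Math.* 380 (1987).

[Du] B. Dubrovin, Painlevé transcendents and two-dimensional topological field theory, arXiv:math/9803107.

[G] D. Guzzetti, Inverse problem for semisimple Frobenius manifolds, monodromy data and the Painlevé VI equation, arXiv:math/0010235.

[G1] D. Guzzetti, On the critical behavior, the connection problem and the elliptic representation of a Painlevé VI equation, *Math. Phys. Anal. Geom.* 4 (2001), 293–377.

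[G2] D. Guzzetti, A review of the sixth Painlevé equation, *Constr. Approx.* 41 (2015), 495–527.

[GR] A. Gorodentsev, A. Rudakov, Exceptional vector bundles on projective spaces, *Duke Math. J.* 54 (1987).

[GTX] S. Guo, G. Tian, T. Xu, All-genus large-degree asymptotics for Gromov–Witten invariants of the projective plane, arXiv:2608.18883.

[J] M. Jimbo, Monodromy problem and the boundary condition for some Painlevé equations, *Publ. RIMS* 18 (1982).

[M] Yu. I. Manin, Sixth Painlevé equation, universal elliptic curve, and mirror of $\mathbf P^2$, arXiv:alg-geom/9605010.

[TW] G. Tian, D. Wei, Asymptotics of enumerative invariants in $\mathbf{CP}^2$, arXiv:1609.06425.

[Z] A. Zinger, Some conjectures on the asymptotic behavior of Gromov–Witten invariants, arXiv:1610.02971.
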